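\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{thmint}{Theorem}
\newtheorem{corint}[thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{constants}{Constants}
\newenvironment{subproof}{\smallskip\noindent\emph{Proof of Claim.}}{\hfill$\diamondsuit$\par\medskip}

\newcommand{\s}{\mathfrak S}
\newcommand{\C}{\mathcal C}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Stab}{Stab}
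\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

\title[Rigidity of hierarchically hyperbolic groups]{One-ended hyperbolic spaces, model graphs, and quasi-isometric rigidity of hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a general quasi-isometric rigidity theorem for hierarchically hyperbolic groups. Suppose that the maximal hyperbolic space of such a group $G$ is one-ended, and that its product regions are cocompact and chain together to coarsely fill $G$. Then the quasi-isometry group of $G$ is totally disconnected and locally compact, and there is a single locally finite graph on which every group quasi-isometric to $G$ acts geometrically.

The main step is to show that quasi-isometries induce maps of the orthogonality graph whose constants are absolute.
\end{abstract}

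\tableofcontents

\section{Introduction}

This paper is about groups $G$ for which one proper space serves as a model for every group quasi-isometric to $G$. Irreducible higher-rank cocompact lattices and most mapping class groups have this property. Our aim is to show that, for \emph{hierarchically hyperbolic groups} (HHGs), it follows from two connectivity conditions.

Goldsborough, Hagen, Petyt, and Sisto proved that each quasi-isometry of a well-behaved HHG $(G,\s)$ induces a quasi-isometry of the maximal hyperbolic space $\C S$ \cite{GHPS}. In an appendix to their paper, Russell proved a converse when $\C S$ is one-ended, extending work of Rafi--Schleimer on curve graphs \cite{RS}. Together, these results give $\QI(G)\cong\QI(\C S)$. They do not restrict this group, and it can be enormous, as it is when $G$ is the fundamental group of a closed hyperbolic $3$--manifold. We show that it is locally compact as soon as $G$ has enough product regions.

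To state the result, let $\Gamma$ be the \emph{orthogonality graph}. Its vertices are the domains $U\neq S$ with $\C U$ unbounded, and its edges join orthogonal domains. A component of $\Gamma$ is \emph{dense} if the product regions of its vertices coarsely cover $G$. For instance, this holds if $\Gamma$ is nonempty and connected, or if the stabilisers of the vertices of the component generate $G$. Our standing hypotheses, unbounded products and cocompact product regions, are given in Assumption~\ref{ass:main}.

\begin{thmint}\label{thm:main}
Let $(G,\s)$ be an HHG with unbounded products and cocompact product regions. Suppose that $\C S$ is one-ended and that $\Gamma$ has a dense component. Then the following hold.
\begin{enumerate}
\item\label{it:uniform} There exists $K$ such that every quasi-isometry of $G$ lies at finite distance from a $(K,K)$--quasi-isometry.
\item\label{it:lc} The group $\QI(G)$ is a totally disconnected locally compact group. Every finitely generated group quasi-isometric to $G$ is, modulo a finite normal subgroup, a cocompact lattice in $\QI(G)$.
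\item\label{it:graph} There is a connected, locally finite, vertex-transitive graph $\mathcal X$ such that a finitely generated group is quasi-isometric to $G$ if and only if it acts geometrically on $\mathcal X$.
\end{enumerate}
\end{thmint}

Neither connectivity condition can be omitted. A closed hyperbolic $3$--manifold group has $\C S$ one-ended and $\Gamma$ empty. The right-angled Artin group on a path of length three has $\Gamma$ connected and $\C S$ a quasi-tree. Item \eqref{it:uniform} fails for both, because of quasiconformal maps in the first case and Dehn twists in the second.

Quasi-isometric rigidity is known for several families of HHGs, including mapping class groups \cite{Ham,BKMM,Bow}, extensions of lattice Veech groups \cite{DDLS}, and certain Artin and Coxeter groups \cite{HOV,BX}. Each of these proofs is specific to its family. The closest general result that we know is due to Behrstock--Hagen--Sisto \cite[\S5]{BHS4}. Under three assumptions on how top-dimensional flats branch and intersect, they reduce rigidity to computing the automorphisms of a combinatorial structure, and that computation has to be done case by case. Theorem~\ref{thm:main} requires no such computation. It also makes no assumption about branching, and maximal flats may have different dimensions.

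\subsection*{Descent with absolute constants}
In \cite{GHPS}, the constants of the map induced on $\C S$ depend on those of the original quasi-isometry. The main step towards Theorem~\ref{thm:main} removes this dependence. It uses neither connectivity condition. Here $P_V$ is the product region of $V$, and distinct components of $\Gamma$ are at infinite distance.

\begin{thmint}\label{thm:descent}
Let $(G,\s)$ be an HHG with unbounded products and cocompact product regions, and let $f$ be a quasi-isometry of $G$ with quasi-inverse $f'$. There are maps $\phi,\phi'$ from the vertex set of $\Gamma$ to itself such that:
\begin{enumerate}
\item $\phi$ and $\phi'$ are $22$--Lipschitz;
\item $\phi'\phi$ and $\phi\phi'$ move each vertex by at most $1000$;
\item\label{it:track} the diameter of $\pi_S(f(P_V))\cup\rho^{\phi(V)}_S$ is bounded independently of $V$, and likewise for $f'$ and $\phi'$.
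\end{enumerate}
\end{thmint}

When $\Gamma$ is nonempty and connected it is quasi-isometric to $\C S$ (Remark~\ref{rem:connected}). In that case the whole of $\QI(G)$ quasi-acts on $\C S$ with uniform constants, whether or not $\C S$ is one-ended.

\subsection*{Applications}
Quasi-isometric groups need not be measure equivalent in general. For the groups in Theorem~\ref{thm:main} they are.

\begin{corint}\label{cor:ME}
Let $G$ be as in Theorem~\ref{thm:main}, and let $H$ be a finitely generated group quasi-isometric to $G$.
\begin{enumerate}
\item $H$ is measure equivalent to $G$. In particular, their $\ell^2$--Betti numbers are proportional, and $H$ has property (T) if and only if $G$ does.
\item $\Out(H)$ is finite.
\item Isomorphic finite-index subgroups of $H$ have the same index.
\end{enumerate}
\end{corint}

Thus, in this class, rigidity for measure equivalence implies rigidity for quasi-isometry. For example, one recovers the quasi-isometric rigidity of mapping class groups from Kida's theorem \cite{Kid}; see Remark~\ref{rem:mcg}.

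One-endedness of $\C S$ holds whenever the Morse boundary of $G$ is connected. Using work of Cordes--Levcovitz \cite{CL}, we can therefore read off the hypotheses for a right-angled Coxeter group from its defining graph. The two graph conditions below are recalled in Section~\ref{sec:applications}.

\begin{corint}\label{cor:racg}
Let $W$ be a one-ended right-angled Coxeter group whose defining graph is $\mathcal{CFS}$ and wide-avoidant. Then the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:ME} hold for $W$.
\end{corint}

By \cite{Lev,CL}, this covers the right-angled Coxeter groups that have quadratic divergence and connected Morse boundary, in every dimension.

\subsection*{Questions}
Theorem~\ref{thm:main} does not say that groups quasi-isometric to $G$ are virtually isomorphic to $G$. That would follow if $\QI(G)$ were discrete, but it need not be (Remark~\ref{rem:nondiscrete}).

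\begin{question}
Under the hypotheses of Theorem~\ref{thm:main}, when is $\QI(G)$ discrete? When it is not, are its cocompact lattices abstractly commensurable?
\end{question}

Our proof needs a dense component, which is a form of thickness of order one.

\begin{question}
Does Theorem~\ref{thm:main} hold for every thick HHG with cocompact product regions and one-ended $\C S$?
\end{question}

\subsection*{Outline of paper and proofs}
Section~\ref{sec:background} contains our assumptions and the results that we quote.

Theorem~\ref{thm:descent} is proved in Section~\ref{sec:descent}. As in \cite{GHPS}, we cone off top-dimensional product regions repeatedly, so that each domain $U$ belongs to a top-dimensional flat at some stage. The image of a flat is close to a union of orthants, and the number of these depends on the quasi-isometry. However, the image of a single orthant lies near a single flat, so the domains involved form a subset of $\Gamma$ of diameter at most three. Coarse intersections of flats are used in a similar way in \cite{Hua,BHS4}. To reach lower-dimensional flats, we sweep out $P_U$ by top-dimensional ones and show that their images all project to the same place in any distant domain.

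In Section~\ref{sec:uniform} we rebuild the quasi-isometry from the map $\phi$. The idea, which comes from \cite{RS} and Russell's appendix, is that one-endedness allows us to walk around any given domain. Section~\ref{sec:model} constructs the topology on $\QI(G)$, in the manner of Margolis's topological completions \cite{Mar}, and completes the proof of Theorem~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:applications}.

\section{Background and assumptions}\label{sec:background}

Finitely generated groups carry word metrics, and a \emph{path in $G$} is an edge path in the Cayley graph. A $K$--quasi-isometry is a $(K,K)$--quasi-isometry. The group $\QI(G)$ consists of the quasi-isometries of $G$ modulo finite distance. We say that $A$ is \emph{coarsely contained} in $B$ if it lies in a finite neighbourhood of $B$. A geodesic space is \emph{one-ended} if the complement of each closed ball has exactly one unbounded component.

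\subsection{Hierarchical hyperbolicity}
We refer to \cite{BHS2} for the definition of a hierarchically hyperbolic space (HHS). We write $\nest$, $\bot$, $\trans$ for nesting, orthogonality, and transversality, $\pnest$ for proper nesting, and $S$ for the maximal domain. We abbreviate $d_{\C U}(\pi_U(x),\pi_U(y))$ to $d_U(x,y)$, and call $U$ \emph{unbounded} if $\C U$ is. For a suitable constant $E$, the following standard facts hold.

\begin{itemize}
\item The maps $\pi_U$ are $E$--coarsely Lipschitz, and the distance formula holds. In particular, a bound on all the $d_U(x,y)$ gives a bound on $d(x,y)$.
\item \emph{Bounded geodesic image.} If $Z\pnest U$ and $d_Z(x,y)>E$, then every geodesic from $\pi_U(x)$ to $\pi_U(y)$ passes within $E$ of $\rho^Z_U$.
\item The product region $P_U$ consists of the points that project $E$--close to $\rho^U_Z$ whenever $Z\trans U$ or $U\pnest Z$. It is coarsely a product $F_U\times E_U$. On a \emph{parallel copy} of $F_U$, the projections to domains not nested in $U$ are uniformly bounded. If $V\bot U$, then each parallel copy of $F_V$ is coarsely contained in $P_U$.
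\item If $U\bot V$, then $\rho^U_Z$ and $\rho^V_Z$ are $E$--close whenever both are defined \cite[Lem.~1.5]{DHS}.
\item Any two points are joined by a hierarchy path. Any three points have a \emph{coarse median}, whose projection to each $\C Z$ is $E$--close to a centre of the triangle formed by their projections.
\end{itemize}

We work in the slightly more general setting of $G$--HHSs \cite[Def.~7.6]{GHPS}. Thus $G$ acts equivariantly on an HHS structure $(G,\s)$, and the bounded domains have uniformly bounded diameter.

\begin{assumption}\label{ass:main}
$(G,\s)$ is a $G$--HHS in which the maps $\pi_U$ are uniformly coarsely surjective, and the following hold.
\begin{enumerate}
\item \emph{Unbounded products.} Every unbounded $U\ne S$ is orthogonal to some unbounded domain.
\item \emph{Cocompact product regions.} There are finitely many $G$--orbits of unbounded domains $U$, and for each of them $\Stab(U)$ acts cocompactly on $P_U$.
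\end{enumerate}
\end{assumption}

The first item can be arranged by the maximisation procedure of \cite[\S3]{ABD}, which does not change the product regions of the domains it keeps. The second implies that $\Stab(U)$ acts coboundedly on $\C U$, so $(G,\s)$ is well behaved in the sense of \cite[Def.~6.9]{GHPS}. Assumption~\ref{ass:main} is in force throughout.

\subsection{The orthogonality graph}
By unbounded products, $\Gamma$ has no isolated vertices. If $V\nest U$ are vertices, then any neighbour of $U$ is a neighbour of $V$. Hence
\begin{equation}\label{eq:trans}
d_\Gamma(U,V)\geq3\quad\Longrightarrow\quad U\trans V.
\end{equation}

\begin{lemma}\label{lem:dense}
A component of $\Gamma$ is dense if and only if its $G$--orbit is finite, and there are finitely many dense components. For each $c$ there exists $c'$ such that if $U$ and $V$ lie in the same dense component and $d(P_U,P_V)\le c$, then $d_\Gamma(U,V)\le c'$.
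\end{lemma}

\begin{proof}
By cocompactness, the elements $g$ for which $gP_U$ meets a given ball lie in finitely many left cosets of $\Stab(U)$. So only finitely many vertices have product regions meeting that ball. If $\Lambda$ is dense, then all its translates contain such a vertex for one fixed ball, so its orbit is finite. Conversely, a component with finite-index stabiliser is dense. There are finitely many such components because there are finitely many orbits of vertices. Finally, the pairs $(U,V)$ in the last statement fall into finitely many $G$--orbits.
\end{proof}

\subsection{Factored spaces and levels}
Let $\mathcal V\subset\s\smallsetminus\{S\}$ be closed under passing to nested domains. The associated \emph{factored space} is $G$ with the metric obtained by making each parallel copy of each $F_V$, $V\in\mathcal V$, have diameter at most one. It is an HHS with index set $\s\smallsetminus\mathcal V$, with the same hyperbolic spaces and projections, and with constants depending only on $(G,\s)$ \cite[\S2]{BHS3}. Its product regions and their factors coarsely agree, in the factored metric, with those of $G$.

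Suppose that $\Gamma$ is nonempty, and let $\s_0=\s$. Given $\s_i$, let $\nu_i$ be the largest size of a set of pairwise orthogonal unbounded domains in $\s_i$, and call a set of this size a \emph{top clique}. If $\nu_i\ge2$, form $\s_{i+1}$ by deleting every domain that is nested in a member of a top clique. The $\nu_i$ strictly decrease, so we stop at some $\s_n$ with $\nu_n\le1$. Let $X_i$ be the factored space with index set $\s_i$. Each $\s_i$ is $G$--invariant, so $G$ acts on $X_i$ by uniform quasi-isometries.

The \emph{level} of a vertex $U$ is the largest $i$ with $U\in\s_i$. A vertex of level $i$ belongs to a top clique of $\s_i$: if $i<n$, substitute it for the member of a top clique in which it is nested. Every edge of $\Gamma$ has an endpoint of level less than $n$.

\begin{theorem}[{\cite[Thm~6.10, and Lem.~6.7 and its proof]{GHPS}}]\label{thm:GHPS}
Every quasi-isometry $f$ of $G$ is a quasi-isometry of each $X_i$. Moreover, there is a quasi-isometry $\bar f$ of $\C S$ such that $\bar f\pi_S$ and $\pi_Sf$ are at finite distance.
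\end{theorem}

\subsection{Flats and orthants}
Let $\sigma=\{U_1,\dots,U_\nu\}$ be a top clique of $\s_i$. No two unbounded domains of $\s_i$ nested in $U_j$ are orthogonal, so the factor $F_{U_j}$ of $X_i$ is hyperbolic \cite[Cor.~2.16]{BHS4}. The product $\prod_jF_{U_j}$ quasi-isometrically embeds in $X_i$ as the product region of $\sigma$.

\begin{definition}
An \emph{orthant} with \emph{support} $\sigma$ is a product of quasigeodesic rays in the $F_{U_j}$, where the $j$th ray has unbounded projection to $\C U_j$. A \emph{flat} with support $\sigma$ is a product of quasigeodesic lines, each made of two such rays.
\end{definition}

These orthants are the standard orthants of \cite{BHS4}. Since each $\C U_j$ is unbounded and has cobounded isometry group, it has at least two boundary points. So every top clique supports a flat, and every orthant is coarsely contained in a flat with the same support.

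The following combines the quasiflats theorem with its two quantitative refinements. It applies to $X_i$ because bounded domains are uniformly bounded.

\begin{theorem}[{\cite[Thms~4.14 and 4.16, Lem.~4.17]{BHS4}}]\label{thm:quasiflats}
For each $K$ there exists $L$ such that the following holds. Let $Q$ be the image of a $K$--quasi-isometric embedding $\mathbb R^{\nu_i}\to X_i$. Then $Q$ is at finite Hausdorff distance from a finite union of orthants $Q_1,\dots,Q_N$. These can be chosen so that, for every $Z\in\s_i$, the set $\pi_Z(Q)$ lies in the $L$--neighbourhood of the union of all geodesics with endpoints in $\pi_Z(\bigcup_jQ_j)$.
\end{theorem}

For $A\subset G$, we write
\[
\Dom_i(A)=\{Z\in\s_i\,:\,\pi_Z(A)\text{ is unbounded}\}.
\]
This commutes with finite unions, and is monotone under coarse containment in $X_i$. If $A$ is a flat or an orthant of $X_i$, then $\Dom_i(A)$ is its support, by bounded geodesic image. The $j$th ray of an orthant projects to an unbounded unparametrised quasigeodesic in $\C U_j$. Hence an unbounded subset of $X_i$ that is coarsely contained in a finite union of orthants has nonempty $\Dom_i$.

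\section{Descent to the orthogonality graph}\label{sec:descent}

In this section we prove Theorem~\ref{thm:descent}. We may assume that $\Gamma$ is nonempty. Fix a quasi-isometry $f$ of $G$ and a quasi-inverse $f'$. Unless we say otherwise, coarse containment refers to $X_i$.

\begin{lemma}\label{lem:orthant}
If $O$ is an orthant of $X_i$, then $\Dom_i(f(O))$ is contained in a top clique.
\end{lemma}

\begin{proof}
We first show that if $O$ is coarsely contained in a finite union of orthants, then it is coarsely contained in one of them. Write $O=\prod_j\gamma_j$, and consider the diagonal points $(\gamma_1(t),\dots,\gamma_\nu(t))$ for $t\in\mathbb N$. Infinitely many of them lie in a fixed neighbourhood of a single orthant $O'=\prod_j\gamma_j'$ of the union. These points have unbounded projection to each domain in the support of $O$, so $O$ and $O'$ have the same support. After reordering, $\gamma_j$ and $\gamma'_j$ are quasigeodesic rays in the same hyperbolic space that come boundedly close at arbitrarily late times. They are therefore at finite Hausdorff distance, and so are $O$ and $O'$.

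Now $O$ is coarsely contained in a flat. By Theorems~\ref{thm:GHPS} and~\ref{thm:quasiflats}, $f(O)$ is coarsely contained in a finite union of orthants, and hence in a finite union of flats $A_1,\dots,A_N$. Thus $O$ is coarsely contained in $\bigcup_kf'(A_k)$. Each $f'(A_k)$ is at finite Hausdorff distance from a finite union of orthants. By the first paragraph, $O$ is coarsely contained in a single $f'(A_k)$. So $f(O)$ is coarsely contained in $A_k$, and $\Dom_i(f(O))$ lies in the support of $A_k$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $A$ be a flat of $X_i$. For each coordinate ray $\gamma$ of $A$, the set $\Dom_i(f(\gamma))$ is nonempty. If $i<n$, then $\Dom_i(f(A))$ is a subset of $\Gamma$ of diameter at most $3$.
\end{lemma}

\begin{proof}
The set $f(\gamma)$ is unbounded in $X_i$ and is coarsely contained in a finite union of orthants, which gives the first statement.

Suppose that $i<n$, so that $\nu_i\ge2$ and top cliques are cliques of $\Gamma$. The flat $A$ is the union of $2^{\nu_i}$ orthants. Given two of them, $O$ and $O'$, there is a third, $O''$, that shares its first coordinate ray with $O$ and its second with $O'$. By the first statement, $\Dom_i(f(O''))$ meets both $\Dom_i(f(O))$ and $\Dom_i(f(O'))$. Each of these three sets has diameter at most $1$, by Lemma~\ref{lem:orthant}.
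\end{proof}

For a vertex $U$ of level $i$, set
\[
D_f(U)=\Dom_i(f(P_U)).
\]
Since $\pi_S(P_U)$ is bounded, Theorem~\ref{thm:GHPS} shows that $S\notin D_f(U)$. Thus $D_f(U)$ is a set of vertices of $\Gamma$. The next proposition is the heart of the argument. It controls the image of the whole product region, including the directions that lie in no top-dimensional flat through $U$.

\begin{proposition}\label{prop:product}
If $U$ has level $i<n$, then $D_f(U)$ has diameter at most $22$ in $\Gamma$.
\end{proposition}

\begin{proof}
Fix a flat $A=\gamma_1\times\dots\times\gamma_\nu$ of $X_i$ whose support $\sigma$ contains $U$, with $\gamma_1\subset F_U$. Fix $W\in\Dom_i(f(A))$.

\begin{claim}\label{claim:nine}
For every $g\in\Stab(U)$, the set $\Dom_i(f(gA))$ lies in the ball of radius $9$ about $W$.
\end{claim}

\begin{subproof}
The flat $gA$ has support $g\sigma$, which contains $U$. So we can form the flat
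\[
A'=\gamma_1\times g\gamma_2\times\dots\times g\gamma_\nu
\]
with support $g\sigma$. By the distance formula, the first coordinate line of $A'$ is at finite Hausdorff distance from that of $A$, and its second coordinate line is at finite Hausdorff distance from that of $gA$. By Lemma~\ref{lem:flat}, the set $\Dom_i(f(A'))$ meets both $\Dom_i(f(A))$ and $\Dom_i(f(gA))$, and all three sets have diameter at most $3$.
\end{subproof}

Let $Z\in\s_i$ be a vertex with $d_\Gamma(Z,W)\ge12$, possibly in another component. By \eqref{eq:trans}, every vertex within $9$ of $W$ is transverse to $Z$.

\begin{claim}\label{claim:bounded}
The distance from points of $\pi_Z(f(gA))$ to $\rho^W_Z$ is bounded independently of $g\in\Stab(U)$.
\end{claim}

\begin{subproof}
The sets $f(gA)$ are $K$--quasiflats of $X_i$, for some $K$ that depends on $f$ and $A$ but not on $g$. Let $L$ and $Q_1,\dots,Q_N$ be given by Theorem~\ref{thm:quasiflats}. If $V$ is in the support of some $Q_j$, then $V\in\Dom_i(f(gA))$. By Claim~\ref{claim:nine}, there is a path of length at most $9$ from $V$ to $W$ in $\Gamma$. All its vertices are transverse to $Z$, and consecutive ones are orthogonal. Hence the distance between $\rho^V_Z$ and $\rho^W_Z$ is bounded in terms of $E$. Since $Q_j$ lies in the product region of $V$, the set $\pi_Z(Q_j)$ is uniformly close to $\rho^V_Z$.

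Thus $\pi_Z(\bigcup_jQ_j)$ lies in a ball about $\rho^W_Z$ whose radius depends only on $(G,\s)$. The last part of Theorem~\ref{thm:quasiflats} now gives the claim, because $L$ does not depend on $g$.
\end{subproof}

By cocompactness, $P_U$ is coarsely contained in $\Stab(U)\cdot A$. So Claim~\ref{claim:bounded} shows that $\pi_Z(f(P_U))$ is bounded, that is, $Z\notin D_f(U)$. We conclude that $D_f(U)$ lies in the ball of radius $11$ about $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
For each vertex $V$, fix a parallel copy $F_V\subset P_V$ in $G$. If $V$ has level $j$, then $F_V$ coarsely contains, in $X_j$, a coordinate line of a flat. By Lemma~\ref{lem:flat} we can choose
\[
\phi(V)\in\Dom_j(f(F_V))\subset D_f(V).
\]
Define $\phi'$ from $f'$ in the same way.

\textbf{Lipschitz bound:} Let $U\bot V$ be vertices of levels $i\le j$. Then $i<n$. In the word metric, $F_V$ is coarsely contained in $P_U$, so $f(P_U)$ has unbounded projection to $\phi(V)$. Also, $\phi(V)\in\s_j\subset\s_i$. Hence both $\phi(U)$ and $\phi(V)$ lie in $D_f(U)$, and Proposition~\ref{prop:product} gives $d_\Gamma(\phi(U),\phi(V))\le22$.

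\textbf{Coarse inverse:} Let $U$ have level $i<n$, and let $A$ be a flat of $X_i$ whose support $\sigma$ contains $U$. Choose an orthant $Q$ that is coarsely contained in $f(A)$, and a domain $Z$ in its support. Then $Z\in D_f(U)$, because $A$ is coarsely contained in $P_U$. Moreover, $Z$ has level $i$, because it lies in a top clique of $\s_i$.

The set $f'(Q)$ is unbounded and coarsely contained in $A$, so it has unbounded projection to some $U'\in\sigma$. As $Q$ is coarsely contained in $P_Z$, we have $U'\in D_{f'}(Z)$. Applying Proposition~\ref{prop:product} to $f$ and to $f'$, we get
\begin{align*}
d_\Gamma(\phi'\phi(U),U)&\le d_\Gamma(\phi'\phi(U),\phi'(Z))+d_\Gamma(\phi'(Z),U')+d_\Gamma(U',U)\\
&\le22^2+22+1=507.
\end{align*}
A vertex of level $n$ has a neighbour of lower level, so it is moved by at most $22^2+507+1<1000$. The argument for $\phi\phi'$ is the same.

\textbf{Agreement with $f$:} The sets $\pi_S(P_V)$ are uniformly bounded, so by Theorem~\ref{thm:GHPS} the diameter of $\pi_S(f(P_V))$ is bounded independently of $V$. Since $f(P_V)$ has unbounded projection to $\phi(V)$, some geodesic between two points of $\pi_S(f(P_V))$ passes within $E$ of $\rho^{\phi(V)}_S$. This proves \eqref{it:track}.
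\end{proof}

\section{Uniform quasi-isometries}\label{sec:uniform}

Here we prove Theorem~\ref{thm:main}.\eqref{it:uniform}. In this section, \emph{uniform} means depending only on $(G,\s)$, and in particular not on any quasi-isometry.

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:chain}
For each $c$ there exists $c'$ such that the following holds for every component $\Lambda$ of $\Gamma$. Suppose that $d_Z(y,z)\le c$ for $Z=S$ and for all vertices $Z\notin\Lambda$. Then there is a sequence $y=y_0,\dots,y_m=z$ in $G$, with $m\le c'$, in which any two consecutive points either are adjacent or lie in a common $P_V$ with $V\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of domains that are nested in vertices of $\Lambda$. A domain outside $\mathcal V$ is $S$, or a vertex outside $\Lambda$, or bounded. So the distance from $y$ to $z$ in the factored space of $\mathcal V$ is bounded in terms of $c$. This gives a sequence of bounded length in which consecutive points either are adjacent or lie in a parallel copy of some $F_V$ with $V\in\mathcal V$.

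If $V$ is unbounded then $V\in\Lambda$, as required. If $V$ is bounded, then the two points have uniformly close projections to every domain that is not properly nested in $V$. Coning off the domains properly nested in $V$, we can replace this step by a uniformly short sequence whose long steps lie in parallel copies of $F_{V'}$ with $V'\pnest V$. This process terminates because nesting chains have bounded length.
\end{proof}

\begin{remark}\label{rem:connected}
Suppose that $\Gamma$ is nonempty and connected. The map $V\mapsto\rho^V_S$ from $\Gamma$ to $\C S$ is coarsely Lipschitz and coarsely surjective. By Lemmas~\ref{lem:chain} and~\ref{lem:dense}, it has a coarsely Lipschitz coarse inverse. So it is a quasi-isometry.
\end{remark}

For the rest of this section and the next, we assume the hypotheses of Theorem~\ref{thm:main}. The action of $G$ on $\C S$ is cobounded and acylindrical \cite[Thm~14.3]{BHS1}, and it is non-elementary because $\C S$ is one-ended. Using three independent loxodromics, fix paths $r_1,r_2,r_3\colon\mathbb N\to G$ starting at $1$ whose projections to $\C S$ are quasigeodesic rays with distinct endpoints.

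\begin{lemma}\label{lem:detour}
There exists $c_0$ such that the following holds for all $q\in\C S$ and $R,T\ge0$. Suppose that the projections to $\C S$ of two tails $xr_j[T,\infty)$ and $x'r_{j'}[T,\infty)$ both miss $B(q,R+2c_0)$. Then $xr_j(T)$ and $x'r_{j'}(T)$ are joined by a path in $G$ whose projection misses $B(q,R)$.
\end{lemma}

\begin{proof}
The projected tails are unbounded and have steps of uniformly bounded size. So if $c_0$ is large, both initial points project to the unique unbounded component of $\C S\smallsetminus B(q,R+c_0)$. Join their projections by a path in that component, and lift a $1$--dense sequence of its points to $G$. Join consecutive lifts by hierarchy paths. These project uniformly close to the chosen path, so they miss $B(q,R)$ if $c_0$ is large.
\end{proof}

\begin{lemma}\label{lem:identity}
For each $K$ there exists $M$ such that the following holds. If $h\colon G\to G$ is $K$--coarsely Lipschitz and $d_S(h(x),x)\le K$ for all $x$, then $d(h(x),x)\le M$ for all $x$.
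\end{lemma}

\begin{proof}
Choose $t$ so that the points $\pi_S(r_j(t))$ are pairwise far apart compared with $K+E$. Given $x\in G$ and $Z\ne S$, one of the three points $y=xr_j(t)$ projects far from $\rho^Z_S$. Bounded geodesic image gives $d_Z(y,h(y))\le E$. Both $d(x,y)$ and $d(h(x),h(y))$ are bounded in terms of $K$, and hence so is $d_Z(x,h(x))$. The distance formula finishes the proof.
\end{proof}

\subsection{Rebuilding a quasi-isometry}
For each of the finitely many dense components $\Lambda$ and each $x\in G$, fix a vertex $U^\Lambda_x\in\Lambda$ whose product region is uniformly close to $x$.

\begin{proposition}\label{prop:rebuild}
There is a uniform constant $K$ such that the following holds. Let $f,f',\phi,\phi'$ be as in Theorem~\ref{thm:descent}. Let $\Lambda$ be a dense component, and let $\Lambda'$ be the component containing $\phi(\Lambda)$. For each $x\in G$, let $W_x=\phi(U^\Lambda_x)$ and choose $w_x\in P_{W_x}$. Then there is a map $F\colon G\to G$ such that:
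\begin{enumerate}
\item\label{it:lip} $F$ is $K$--coarsely Lipschitz;
\item\label{it:finite} $F$ is at finite distance from $f$;
\item\label{it:outside} $d_Z(F(x),w_x)\le K$ for $Z=S$ and for all vertices $Z\notin\Lambda'$.
\end{enumerate}
\end{proposition}

For each vertex $Z$, fix a point $p_Z\in\rho^{\phi'(Z)}_S$. The following constants are uniform.

\begin{constants}\quad
\begin{itemize}
\item $k$ is such that $d_\Gamma(W_x,W_y)\le k$ whenever $x,y\in G$ are adjacent. It exists by Lemma~\ref{lem:dense} and Theorem~\ref{thm:descent}.
\item $R$ is such that $d_\Gamma(Z,W_x)\le k+2$ implies $\pi_S(x)\in B(p_Z,R)$. It exists because in that case $d_\Gamma(\phi'(Z),U^\Lambda_x)\le22(k+2)+1000$.
\item $c_0$ is given by Lemma~\ref{lem:detour}.
\item $T$ is such that the projections of the three tails $r_j[T,\infty)$ to $\C S$ are pairwise more than $6R+4c_0$ apart.
\end{itemize}
\end{constants}

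\begin{proof}[Proof of Proposition~\ref{prop:rebuild}]
Define $F(x)$ to be a coarse median of the three points $w_{xr_j(T)}$.

The vertices $W_{xr_j(T)}$ are within $kT$ of $W_x$ in $\Lambda'$, and every vertex of $\Lambda'$ is transverse to every vertex outside $\Lambda'$. So for $Z$ as in \eqref{it:outside}, all three points project to $\C Z$ uniformly close to $\rho^{W_x}_Z$. This proves \eqref{it:outside}. It also bounds $d_S(F(x),F(x'))$ uniformly when $x$ and $x'$ are adjacent.

Now fix an arbitrary vertex $Z$.

\begin{claim}\label{claim:step}
If $y,y'\in G$ are adjacent and $\pi_S(y)\notin B(p_Z,R)$, then $d_Z(w_y,w_{y'})$ is uniformly bounded.
\end{claim}

\begin{subproof}
By the choice of $R$, we have $d_\Gamma(Z,W_y)\ge k+3$. By \eqref{eq:trans}, all vertices of a geodesic from $W_y$ to $W_{y'}$ are transverse to $Z$. This geodesic has length at most $k$, so $\rho^{W_y}_Z$ and $\rho^{W_{y'}}_Z$ are uniformly close.
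\end{subproof}

Call a pair $(x,j)$ \emph{clear} if the projection of $xr_j[T,\infty)$ to $\C S$ misses $B(p_Z,3R+2c_0)$. By the choice of $T$, for each $x$ at least two of the three pairs $(x,j)$ are clear.

\begin{claim}\label{claim:clear}
Suppose that $d(x,x')\le1$ and that $(x,j)$ and $(x',j')$ are clear. Then $d_Z(w_{xr_j(T)},w_{x'r_{j'}(T)})$ is uniformly bounded.
\end{claim}

\begin{subproof}
By Claim~\ref{claim:step}, it suffices to join $xr_j(T)$ to $x'r_{j'}(T)$ by a path of uniformly bounded length whose projection misses $B(p_Z,R)$. Consider a geodesic in $G$ between these points. It has length at most $2T+1$, so we are done unless one of its vertices, $v$, projects into $B(p_Z,R)$. In that case, with $q=\pi_S(v)$,
\[
B(p_Z,R)\subset B(q,2R)\quad\text{and}\quad B(q,2R+2c_0)\subset B(p_Z,3R+2c_0).
\]
Lemma~\ref{lem:detour} provides a path between the two points whose projection misses $B(q,2R)$. The length of a shortest such path depends only on $x^{-1}x'$, $x^{-1}v$, $j$, and $j'$. These range over a finite set that does not depend on $f$ or $Z$, so the length is uniformly bounded.
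\end{subproof}

Taking $x'=x$ in Claim~\ref{claim:clear}, we see that two of the three points defining $F(x)$ have uniformly close projections to $\C Z$, and that
\begin{equation}\label{eq:median}
d_Z(F(x),w_{xr_j(T)})\text{ is uniformly bounded whenever $(x,j)$ is clear.}
\end{equation}
Applying the claim again, $d_Z(F(x),F(x'))$ is uniformly bounded for adjacent $x,x'$. The remaining domains are uniformly bounded, so the distance formula gives \eqref{it:lip}.

It remains to prove \eqref{it:finite}. From here on, bounds may depend on $f$, but not on $x$ or $Z$. By Theorem~\ref{thm:descent}.\eqref{it:track}, there exists $C$ with $d_S(w_y,f(y))\le C$ for all $y\in G$. Together with \eqref{it:outside}, this bounds $d_S(F(x),f(x))$.

By Theorem~\ref{thm:GHPS}, we can choose $T'\ge T$ so that, for every $x$, the three points $\pi_S(f(xr_j(T')))$ are pairwise far apart compared with $C+E$. Then at most one of them lies within $C+2E$ of $\rho^Z_S$. Since two of the pairs $(x,j)$ are clear, there is a clear pair for which the point $y=xr_j(T')$ has $\pi_S(f(y))$ further than $C+2E$ from $\rho^Z_S$. Consider the sequence
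\[
F(x),\quad w_{xr_j(T)},\quad w_y,\quad f(y),\quad f(x).
\]
Consecutive terms have boundedly close projections to $\C Z$. For the first pair this is \eqref{eq:median}. For the second it is Claim~\ref{claim:step}, applied $T'-T$ times along the tail. For the third it is bounded geodesic image, and for the last it holds because $d(x,y)\le T'$. Thus $d_Z(F(x),f(x))$ is bounded, and \eqref{it:finite} follows from the distance formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.\eqref{it:uniform}]
Given $f$, choose a dense component $\Lambda$, and let $F$ and $\Lambda'$ be as in Proposition~\ref{prop:rebuild}. By \eqref{it:outside} and Lemma~\ref{lem:chain}, the points $w_x$ and $F(x)$ are joined by a uniformly short sequence whose long steps lie in product regions of vertices of $\Lambda'$. In particular, $F(x)$ is uniformly close to one of these product regions or to $P_{W_x}$. The image of $F$ is coarsely dense by \eqref{it:finite}, so $\Lambda'$ is a dense component.

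We can therefore apply Proposition~\ref{prop:rebuild} to $f'$ and $\Lambda'$, obtaining a map $F'$. Note that $\phi'(\Lambda')\subset\Lambda$. Applying Lemma~\ref{lem:dense} along the above sequence shows that $U^{\Lambda'}_{F(x)}$ is uniformly close to $W_x=\phi(U^\Lambda_x)$ in $\Gamma$. By Theorem~\ref{thm:descent}, $\phi'(U^{\Lambda'}_{F(x)})$ is uniformly close to $U^\Lambda_x$. Item \eqref{it:outside} for $F'$ now shows that $d_S(F'F(x),x)$ is uniformly bounded.

By Lemma~\ref{lem:identity}, $F'F$ is uniformly close to the identity. Symmetrically, so is $FF'$. As both $F$ and $F'$ are uniformly coarsely Lipschitz, $F$ is a uniform quasi-isometry, and it lies at finite distance from $f$.
\end{proof}

\section{The model graph}\label{sec:model}

We now complete the proof of Theorem~\ref{thm:main}. Write $\mathcal Q=\QI(G)$. Using item \eqref{it:uniform}, represent each $\alpha\in\mathcal Q$ by a $K$--quasi-isometry, written $x\mapsto\alpha\cdot x$.

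Loxodromics for $\C S$ are Morse in $G$ \cite[Cor.~6.2]{ABD}, so the Morse boundary of $G$ has at least three points. By \cite[Prop.~4.21]{Mar}, $G$ is \emph{tame}: for each $k$, any two $k$--quasi-isometries at finite distance are at distance bounded in terms of $k$. So there exists $M$ such that any two $K$--quasi-isometries at finite distance are $M$--close, and
\[
d(\alpha\cdot(\beta\cdot x),(\alpha\beta)\cdot x)\le M\quad\text{for all }\alpha,\beta\in\mathcal Q,\ x\in G.
\]
Call a subset of $\mathcal Q$ \emph{bounded} if $d(\alpha\cdot1,1)$ is bounded on it. The next proposition is an instance of a topological completion \cite{Mar}. We include the short proof.

\begin{proposition}\label{prop:topology}
There is a locally compact group topology on $\mathcal Q$ whose relatively compact subsets are the bounded ones. If $H$ is a finitely generated group quasi-isometric to $G$, then the induced homomorphism $\theta\colon H\to\mathcal Q$ has finite kernel, and its image is a cocompact lattice.
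\end{proposition}

\begin{proof}
Let $B_m$ be the ball of radius $m$ about $1\in G$, and let $\mathcal N_m$ be the set of $\alpha\in\mathcal Q$ that move each point of $B_m$ by at most $M$. We first show:
\begin{equation}\label{eq:improve}
\begin{gathered}
\text{for all $m$ and $t$ there exists $m'$ such that}\\
\text{any $\alpha$ moving each point of $B_{m'}$ by at most $t$ lies in $\mathcal N_m$.}
\end{gathered}
\end{equation}
If not, then a sequence of counterexamples subconverges pointwise to a $K$--quasi-isometry that moves every point by at most $t$. By tameness, the limit moves every point by at most $M$. But the terms of the subsequence eventually agree with the limit on $B_m$, a contradiction.

It follows from \eqref{eq:improve} that, given $m$ and $\beta\in\mathcal Q$, the sets $\mathcal N_{m'}\mathcal N_{m'}$, $\mathcal N_{m'}^{-1}$, and $\beta\mathcal N_{m'}\beta^{-1}$ lie in $\mathcal N_m$ for large $m'$. Also, $\bigcap_m\mathcal N_m=\{1\}$. So the $\mathcal N_m$ form a neighbourhood basis at the identity for a metrisable group topology.

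Given a bounded sequence $(\alpha_j)$, pass to a subsequence whose representatives converge pointwise to a $K$--quasi-isometry, with class $\beta$. There exists $t$ such that, for every $m'$, the elements $\beta^{-1}\alpha_j$ eventually move each point of $B_{m'}$ by at most $t$. By \eqref{eq:improve}, $\alpha_j\to\beta$. Thus bounded sets are relatively compact. Since $\mathcal N_0$ is bounded, $\mathcal Q$ is locally compact. Compact sets are covered by finitely many translates of $\mathcal N_0$, so they are bounded.

Finally, let $q\colon H\to G$ be a quasi-isometry with quasi-inverse $q'$, and let $\theta(h)$ be the class of $qhq'$. By tameness, $d(\theta(h)\cdot q(1),q(h))$ is bounded independently of $h$. Hence bounded sets have finite preimage under $\theta$. As $q$ is coarsely surjective, finitely many translates of a bounded set, and hence a single bounded set, meet every coset of $\theta(H)$. So $\theta$ has finite kernel and discrete cocompact image.
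\end{proof}

\begin{lemma}\label{lem:normal}
A nontrivial normal subgroup $N$ of $\mathcal Q$ is not compact, and its centraliser is trivial.
\end{lemma}

\begin{proof}
Suppose that $N$ is compact, and hence bounded. Conjugating by elements of $G$ shows that each element of $N$ moves every point of $G$ a bounded distance. So $N$ is trivial.

By Theorem~\ref{thm:GHPS}, $\mathcal Q$ acts on $\partial\C S$ by homeomorphisms. We check that this action is faithful. The Morse boundary of $G$ embeds in $\partial\C S$ \cite[\S A.4]{GHPS}. So if $\alpha$ acts trivially, then it maps each $G$--translate of the axis of a given loxodromic into a uniform neighbourhood of itself. The axes of two independent loxodromics have bounded coarse intersection, so $\alpha$ moves all points a bounded distance, and $\alpha=1$.

Now take $1\ne\beta\in N$, and let $\zeta$ centralise $N$. Let $g\in G$ be a loxodromic with fixed points $g^\pm$ such that $\beta g^-\ne g^-$. The elements $\beta_j=g^j\beta g^{-j}\beta^{-1}$ lie in $N$. By north--south dynamics, $\beta_j\xi\to g^+$ for every $\xi\ne\beta g^+$. Choosing $\xi$ so that neither $\xi$ nor $\zeta\xi$ is $\beta g^+$, we get
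\[
\zeta g^+=\lim_j\zeta\beta_j\xi=\lim_j\beta_j\zeta\xi=g^+.
\]
The pairs of fixed points of loxodromics are dense in $\partial\C S\times\partial\C S$, and $\beta$ moves every point of some nonempty open set. So the points $g^+$ as above are dense. Hence $\zeta$ acts trivially, and $\zeta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.\eqref{it:lc} and \eqref{it:graph}]
For \eqref{it:lc}, it remains to show that the identity component $\mathcal Q^\circ$ is trivial. We use standard structure theory, as in \cite{BFS}. By the Gleason--Yamabe theorem, $\mathcal Q^\circ$ has a unique maximal compact normal subgroup, and the quotient is a Lie group. That subgroup is normal in $\mathcal Q$, so it is trivial by Lemma~\ref{lem:normal}. The same lemma shows that $\mathcal Q$ has no nontrivial abelian normal subgroup. Hence $\mathcal Q^\circ$ is a semisimple Lie group with trivial centre and no compact factors.

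Suppose that $\mathcal Q^\circ$ is nontrivial. Then its centraliser is trivial, so $\mathcal Q$ embeds in $\Aut(\mathcal Q^\circ)$, and $\mathcal Q^\circ$ has finite index in $\mathcal Q$. By Proposition~\ref{prop:topology}, $G$ is quasi-isometric to a symmetric space of noncompact type. Such a space either is hyperbolic or has no Morse geodesics. But $G$ has a Morse geodesic, and it is not hyperbolic because $\Gamma$ has an edge. This contradiction proves \eqref{it:lc}.

The group $\mathcal Q$ has a finitely generated cocompact lattice, so it is compactly generated. Being totally disconnected, it has a Cayley--Abels graph \cite[\S2.E]{CdlH}. This is a connected locally finite graph $\mathcal X$ on which $\mathcal Q$ acts vertex-transitively with compact open stabilisers. By Proposition~\ref{prop:topology}, every finitely generated group quasi-isometric to $G$ acts geometrically on $\mathcal X$. In particular $G$ does, so the converse follows from the Milnor--\v Svarc lemma.
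\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:ME}]
Identify $\mathcal Q$ with $\QI(H)$, so that $\theta\colon H\to\mathcal Q$ is given by left multiplication. Let $N$ be its finite kernel. Lattices in a common locally compact second countable group are measure equivalent, and finite kernels do not affect measure equivalence. The consequences in the first item are then due to Gaboriau \cite{Gabo} and Furman \cite{Fur}.

An isomorphism $a\colon A\to B$ between finite-index subgroups of $H$ defines a class $\alpha\in\mathcal Q$, and
\[
\alpha\theta(h)\alpha^{-1}=\theta(a(h))\quad\text{for all }h\in A.
\]
Suppose first that $A=B=H$. After composing $a$ with an inner automorphism, we may assume that $\alpha$ lies in a fixed compact set. Then each generator of $H$ has only finitely many possible images under $a$. So $\Out(H)$ is finite.

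In general, $\theta(A)$ and $\theta(B)$ are conjugate lattices in the unimodular group $\mathcal Q$. They have the same covolume, and hence the same index in $\theta(H)$. Also $a(A\cap N)=B\cap N$. Since $[\theta(H):\theta(A)]=[H:A]\,|A\cap N|/|N|$, and similarly for $B$, we get $[H:A]=[H:B]$.
\end{proof}

The following lemma is a convenient way to check one-endedness.

\begin{lemma}\label{lem:one-ended}
Suppose that $G$ acts non-elementarily on $\C S$. If either $\partial\C S$ or the Morse boundary of $G$ is connected, then $\C S$ is one-ended.
\end{lemma}

\begin{proof}
The Morse boundary maps continuously to $\partial\C S$ \cite[\S A.4]{GHPS}. The image is dense, since it contains the fixed points of loxodromics. So in either case $\partial\C S$ is connected.

Let $B$ be a closed ball. Assign to each boundary point the component of $\C S\smallsetminus B$ that contains the tails of the quasigeodesic rays converging to it. This assignment is locally constant, hence constant. By coboundedness, every point of $\C S$ is the origin of three uniform quasigeodesic rays that diverge uniformly. If the point is far from $B$, then one of these rays misses $B$. So every unbounded component is assigned to some boundary point, and there is only one.
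\end{proof}

\begin{remark}\label{rem:mcg}
Let $G$ be the mapping class group of an orientable surface of genus $g$ with $p$ punctures, where $3g+p\geq5$. Its standard HHG structure satisfies Assumption~\ref{ass:main}. The graph $\Gamma$ is connected because the curve graph is. The boundary of the curve graph is connected by a theorem of Gabai \cite{Gab}, so Theorem~\ref{thm:main} applies. Kida proved that every group measure equivalent to $G$ is virtually isomorphic to $G$ \cite{Kid}. By Corollary~\ref{cor:ME}, so is every group quasi-isometric to $G$. This recovers the rigidity theorem of \cite{Ham,BKMM}.
\end{remark}

\subsection{Right-angled Coxeter groups}
Let $\Delta$ be a finite simplicial graph and $W$ its right-angled Coxeter group. The \emph{square graph} of $\Delta$ has a vertex for each diagonal of an induced $4$--cycle, and the two diagonals of each such cycle are joined by an edge. The graph $\Delta$ is $\mathcal{CFS}$ if, for some component of the square graph, every vertex of $\Delta$ either belongs to a diagonal in that component or is adjacent to all other vertices.

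An induced subgraph of $\Delta$ is \emph{wide} if it is the join of two subgraphs, neither of which is a clique. Following \cite{CL}, $\Delta$ is \emph{wide-avoidant} if, for every wide subgraph, any two vertices of $\Delta$ are joined by a path whose interior vertices avoid that subgraph. Cordes and Levcovitz prove that a one-ended $W$ has nonempty connected Morse boundary exactly when $\Delta$ is wide-avoidant.

\begin{proof}[Proof of Corollary~\ref{cor:racg}]
Start with the standard HHG structure on $W$, whose domains are the parallelism classes of cosets of special subgroups (see \cite[\S8]{BHS1} and the introduction of \cite{BHS4}). Apply the maximisation procedure of \cite[\S3]{ABD}. Each vertex of $\Gamma$ is a translate of a special subgroup $W_A$, and the product region of $W_A$ is coarsely $W_A\times W_{\mathrm{lk}(A)}$. This subgroup stabilises the domain, so Assumption~\ref{ass:main} holds.

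A diagonal of an induced $4$--cycle generates an infinite dihedral group, which is a vertex of $\Gamma$. The two diagonals of a cycle give adjacent vertices. So the component of the square graph given by the $\mathcal{CFS}$ condition maps into a single component $\Lambda$ of $\Gamma$. Each standard generator of $W$ either is central or belongs to one of these diagonals, and in both cases it fixes a vertex of $\Lambda$. Thus $\Lambda$ is $W$--invariant, and hence dense.

The Morse boundary of $W$ is nonempty and connected by \cite{CL}. Morse rays project to quasigeodesics in $\C S$ \cite[Cor.~6.2]{ABD}, so $\C S$ is unbounded. The action on it is non-elementary because it is acylindrical and $W$ is not virtually cyclic. Lemma~\ref{lem:one-ended} shows that $\C S$ is one-ended, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:nondiscrete}
The group $\QI(G)$ in Theorem~\ref{thm:main} need not be discrete. Take $\Delta$ as in Corollary~\ref{cor:racg}, with non-adjacent vertices $u$ and $v$. Replace $v$ by two adjacent vertices, each joined to all the old neighbours of $v$. This preserves one-endedness, the $\mathcal{CFS}$ condition, and wide-avoidance. The new graph has an automorphism that swaps the two copies of $v$ and fixes the star of $u$ pointwise.

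As in \cite{HP}, applying this automorphism on the far side of a distant wall of type $u$ gives an automorphism of the Cayley graph. It fixes a large ball and is not at finite distance from the identity. So $\QI(G)$ has nontrivial elements in every neighbourhood of the identity.
\end{remark}

\end{document}
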